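\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{crl}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\oq}{\overline{\mathbb Q}}
\newcommand{\oqp}{\overline{\mathbb Q}_p}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\wh}{\widehat}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}

\title{Note on the algebraic independence of $p$-adic gamma values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
All algebraic relations among the values of Morita's gamma function at rational numbers are expected to come from its functional equations and the Gross--Koblitz formula.
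We prove that at least $\varphi(N)/4$ of the values $\Gamma_p(a/N)$ are algebraically independent if $p\nmid 2N$, $p\not\equiv 1 \bmod N$ and $-1$ is not a power of $p$ modulo $N$; for $N=7,9$ this is the expected number.
The proof rests on a lower bound for the transcendence degree of the crystalline periods of an isogeny which nearly respects Hodge filtrations.
\end{abstract}

\section{Introduction}

Let $p$ be an odd prime. Morita's gamma function $\Gamma_p\colon \Z_p\to\Z_p^\times$ is the continuous extension of
\begin{align*}
n\mapsto(-1)^n\prod_{0<j<n,\ p\nmid j}j \qquad (n\geq 1).
\end{align*}
We fix an embedding $\oq\subset\oqp$ and write $x\equiv y$ if $x^m/y^m\in\oq^\times$ for some $m\geq1$.
Let $N\geq3$ be prime to $p$, let $r$ be the order of $p$ modulo $N$, and let $\langle z\rangle$ denote the fractional part.
For $z=\frac aN$ with $0<a<N$, three kinds of relations are known (see \cite{GK}):
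\begin{align}
&\text{Reflection:}&&\Gamma_p(z)\Gamma_p(1-z)\equiv1, \label{refl}\\
&\text{Multiplication:}&&\prod_{j=0}^{d-1}\Gamma_p(z+\tfrac jd)\equiv\Gamma_p(dz)\quad(p\nmid d), \label{mult}\\
&\text{Gross--Koblitz:}&&\prod_{j=0}^{r-1}\Gamma_p(\langle p^jz\rangle)\equiv1. \label{gk}
\end{align}
The $p$-adic Lang--Rohrlich problem asks whether these account for all algebraic relations.
It is raised explicitly by Chang, Wei and Yu \cite{CWY}, who solve an analogue over function fields.
It belongs to the circle of conjectures of Andr\'e \cite{An} and Ancona--Fr\u{a}\c{t}il\u{a} \cite{AF} on $p$-adic periods.
We put
\begin{align*}
t_p(N):=\operatorname{trdeg}_\Q\Q\bigl(\Gamma_p(\tfrac aN)\mid 0<a<N\bigr).
\end{align*}
If $r=1$, then $t_p(N)=0$ by (\ref{gk}).
We treat the case where $r>1$ and $-1$ is not a power of $p$ modulo $N$. It includes all primes of odd order $r>1$.
In this case
\begin{align}\label{upper}
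t_p(N)\leq\Bigl(1-\frac1r\Bigr)\frac{\varphi(N)}2
\end{align}
(Proposition \ref{frob}), and equality is expected. Our result is the following.

\begin{thm}\label{gamma}
Assume that $p\nmid 2N$, that $p\not\equiv1\bmod N$, and that $-1$ is not a power of $p$ modulo $N$. Then
\begin{align*}
t_p(N)\geq\frac{\varphi(N)}4.
\end{align*}
\end{thm}

In the smallest cases of odd order this solves the problem.

\begin{crl}\label{seven}
If $p\equiv2,4\bmod7$, then $\Gamma_p(\frac17)$ and $\Gamma_p(\frac27)$ are algebraically independent.
If $p\equiv4,7\bmod9$, then so are $\Gamma_p(\frac19)$ and $\Gamma_p(\frac29)$.
\end{crl}

\begin{proof}
The powers of $p$ are $\{1,2,4\}$ modulo $7$, respectively $\{1,4,7\}$ modulo $9$.
In the second case $\Gamma_p(\frac13)$ is algebraic by (\ref{gk}) with $N=3$.
By (\ref{refl}) and (\ref{gk}), every $\Gamma_p(\frac aN)$ is therefore $\equiv$ to a monomial in the two given numbers.
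Theorem \ref{gamma} gives $t_p(N)\geq\frac32$, so $t_p(N)=2$.
\end{proof}

Theorem \ref{gamma} comes from a statement about arbitrary abelian varieties (Theorem \ref{main}).
An isogeny between the reductions of two abelian varieties of dimension $g$ lifts to a $p$-adic analytic homomorphism between their universal vector extensions.
Suppose that it respects the Hodge filtrations up to an error of rank $e$.
The graph of the lift has dimension $2g$, but it is proper in $g$ directions, and algebraic functions restrict to polynomials in $g-e$ further directions.
So these functions can be approximated as well as functions of only $e$ variables.
This makes certain interpolation determinants very small, and forces the de Rham matrix of the isogeny to have transcendence degree at least $g/e$.
For the gamma function we use a CM-type which Frobenius moves in only two places.

\begin{rmk}
We do not prove equality in {\rm(\ref{upper})} in general: Theorem {\rm\ref{gamma}} gives at least half of the expected number.
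For Euler's gamma function, Chudnovsky {\rm\cite{Ch}} proved that $\pi$ and $\Gamma(\frac14)$ are algebraically independent, and the whole Lang--Rohrlich conjecture follows from results announced by OpenAI in December {\rm2026} (see {\rm\cite{OA}} and the account in {\rm\cite[\S3]{Xi}}).
A proof of the $p$-adic Schanuel conjecture has also been announced (see {\rm\cite[\S3]{Pro}}).
Those statements concern complex periods and the exponential function, and we do not use them.
To our knowledge, no algebraic independence result for the numbers $\Gamma_p(\frac aN)$ has been published.
\end{rmk}

\begin{rmk}
Several of our tools are classical.
The use of quasi-periodic functions for algebraic independence goes back to Chudnovsky {\rm\cite{Ch}}, and interpolation determinants are due to Laurent {\rm\cite{La}}.
Proving algebraic independence by playing an approximation measure against the existence of good algebraic approximations is the method of Roy--Waldschmidt {\rm\cite{RW}} and Laurent--Roy {\rm\cite{LR}}.
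We rely on Philippon's zero estimate {\rm\cite{Ph}} and on Zhang's inequality {\rm\cite{Zh}}.
\end{rmk}

In \S\ref{seciso} we use Coleman's formula to pass from gamma values to Frobenius isogenies.
In \S\ref{secmain} we state the general theorem, deduce Theorem \ref{gamma}, and prove the general theorem granting one $p$-adic estimate (Proposition \ref{small}).
That estimate is proved in \S\ref{secsmall}.

\section{Gamma values in terms of isogenies}\label{seciso}

\subsection{The de Rham matrix of an isogeny}

Let $A$ be an abelian variety over $\oq$ and $A^\natural$ its universal vector extension.
We put $H(A):=\Lie A^\natural$, which is the dual of $H^1_\dR(A/\oq)$.
Let $F(A)\subset H(A)$ be the vector subgroup of $A^\natural$, so that $H(A)/F(A)=\Lie A$.
Good reduction always refers to the place given by $\oq\subset\oqp$, and $\bar A$ denotes the reduction.

\begin{dfn}
Let $A,A'$ have good reduction and let $u\colon\bar A\to\bar A'$ be an isogeny.
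Through the Berthelot--Ogus comparison isomorphism {\rm\cite{BO}}, it induces
\begin{align*}
u_\dR\colon H(A)\otimes_{\oq}\oqp\overset{\sim}{\longrightarrow}H(A')\otimes_{\oq}\oqp.
\end{align*}
\begin{enumerate}
\item We denote by $t(u)$ the transcendence degree of the field generated by the entries of the matrix of $u_\dR$ in $\oq$-bases of $H(A)$ and $H(A')$.
\item We denote by $e(u)$ the rank of the induced map $F(A)\otimes\oqp\to\Lie A'\otimes\oqp$.
\end{enumerate}
\end{dfn}

Suppose that $A,A'$ have complex multiplication by a CM-field $K$, of types $\Xi,\Xi'\subset\mathrm{Hom}(K,\oq)$, and that $u$ is $K$-linear.
Then $u_\dR$ respects the eigenlines of $K$.
The space $F(A)$ is the sum of the eigenlines for $\sigma\notin\Xi$, and $\Lie A'$ is the sum of those for $\sigma\in\Xi'$. Hence
\begin{align}\label{ecm}
e(u)=\#(\Xi'-\Xi).
\end{align}
If $\Xi\neq\Xi'$, there is no non-zero $K$-linear homomorphism $A\to A'$, since it would be an isogeny.

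\subsection{Coleman's formula}

Let $K=\Q(\zeta_N)$ with $p\nmid 2N$.
We identify $b\in(\Z/N)^\times$ with $\sigma_b\colon\zeta_N\mapsto\zeta_N^b$.
Fix $\tau\in\mathrm{Gal}(\oqp/\Q_p)$ inducing the Frobenius on $\Q_p^{\rm ur}$.
It acts on $B_{\rm cris}\otimes_{\Q_p^{\rm ur}}\oqp$ by $\Phi_\tau:=\Phi_{\rm cris}\otimes\tau$.
The $p$-adic counterpart $\varpi$ of $2\pi i$ satisfies $\Phi_\tau\varpi=p\varpi$.
We write $\int_{c,p}$ for the $p$-adic period along a cycle $c$, given by the crystalline comparison isomorphism.

We need Coleman's computation \cite{Co} of the Frobenius on Fermat curves, together with the monomial relations among $p$-adic CM-periods (cf.\ \cite{Og}).
We use them in the form given by Kashio, and only modulo algebraic numbers.

\begin{thm}[{\cite[Theorem 3]{Ka1}, \cite[\S2.1 and Theorem 2.4]{Ka2}}]\label{coleman}
There is a $\Q$-bilinear period symbol $p_{K,p}$ on the space spanned by the $\sigma_b$, with values defined up to $\equiv$, having the following properties.
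\begin{enumerate}
\item Let $A$ be of CM-type $(K,\Xi)$, let $\omega_b\in H^1_\dR(A/\oq)$ be a non-zero eigenvector for $\sigma_b$, and let $c$ be a non-zero rational homology class. Then
$\int_{c,p}\omega_b\equiv\varpi^{1_\Xi(b)}p_{K,p}(\sigma_b,\Xi)$, where $1_\Xi$ is the characteristic function.
\item $p_{K,p}(\sigma_a,\sigma_b)\equiv p_{K,p}(\sigma_1,\sigma_{b/a})$ and $p_{K,p}(\sigma_a,\sigma_b)\,p_{K,p}(\sigma_a,\sigma_{-b})\equiv1$.
\item For $a\not\equiv0\bmod N$ put $\beta_a(b):=\frac12-\langle\frac{ab}N\rangle$ and
$P(a):=\varpi^{\beta_a(1)}p_{K,p}(\sigma_1,\sum_b\beta_a(b)\sigma_b)$. Then
\begin{align*}
\Gamma_p(\langle\tfrac{pa}N\rangle)\equiv P(pa)/\Phi_\tau(P(a)).
\end{align*}
\end{enumerate}
\end{thm}

If $A$ is of type $(K,\Xi)$, its conjugate $A^\tau$ is of type $(K,p\Xi)$ and has reduction $\bar A^{(p)}$.

\begin{prp}\label{frob}
\begin{enumerate}
\item For any CM-type $\Xi$ of $K$, the Frobenius isogeny $u\colon\bar A\to\bar A^{(p)}$, taken relative to the lifts $A$ and $A^\tau$, satisfies $t(u)\leq t_p(N)$.
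\item If $-1$ is not a power of $p$ modulo $N$, then {\rm(\ref{upper})} holds.
\end{enumerate}
\end{prp}

\begin{proof}
For an odd function $\beta\colon(\Z/N)^\times\to\Q$ we put $\beta^{(a)}(b):=\beta(ab)$ and
\begin{align*}
[\beta]:=\varpi^{\beta(1)}p_{K,p}\Bigl(\sigma_1,\sum_b\beta(b)\sigma_b\Bigr),\qquad
\delta(\beta):=[\beta^{(p)}]/\Phi_\tau[\beta].
\end{align*}
Up to $\equiv$, the map $\delta$ is $\Q$-linear, and $\delta(\beta_a)\equiv\Gamma_p(\langle\frac{pa}N\rangle)$.

The functions $\beta_a$ span the space of odd functions.
Indeed, their span is stable under $\beta\mapsto\beta^{(a)}$, and for an odd character $\chi$ of conductor $f$ the sum $\sum_b\chi(b)\beta_{N/f}(b)$ is a non-zero multiple of the value at $0$ of the primitive $L$-function of $\chi$, which does not vanish.
Hence every $\delta(\beta)$ is algebraic over $\Q(\Gamma_p(\frac aN)\mid a)$.

For the first assertion, put $\beta:=1_\Xi-\frac12$.
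The first two parts of Theorem \ref{coleman} give $\int_{c,p}\omega_b\equiv\varpi^{1/2}[\beta^{(b)}]$.
We have $u^*(\omega_b^\tau)=u_b\,\omega_{pb}$ for some $u_b\in\oqp^\times$, and the $u_b$ are the non-zero entries of $u_\dR$ in the dual eigenbases.
Now $u^*(\omega^\tau)$ is the image of $\omega$ under the crystalline Frobenius tensored with $\tau$, and the comparison isomorphism commutes with Frobenius. Therefore
\begin{align*}
u_b=\Phi_\tau\Bigl(\int_{c,p}\omega_b\Bigr)\Big/\int_{c,p}\omega_{pb}\equiv\delta(\beta^{(b)})^{-1}.
\end{align*}

For the second assertion, (\ref{gk}) says that $\delta$ is trivial on the functions $\sum_{j<r}\beta_{p^ja}$.
These span the odd functions invariant under $p$, a subspace of dimension $\varphi(N)/2r$ in a space of dimension $\varphi(N)/2$.
\end{proof}

\section{Main results}\label{secmain}

In the next theorem and its proof, $p$ may be any prime.

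\begin{thm}\label{main}
Let $A,A'$ be abelian varieties of dimension $g\geq 1$ over $\oq$ with good reduction.
Let $K$ be a number field acting on both of them up to isogeny, and assume that there is no non-zero $K$-linear homomorphism $A\to A'$.
Let $u\colon\bar A\to\bar A'$ be a $K$-linear isogeny, and put $e:=\max(e(u),1)$. Then
\begin{align*}
t(u)\geq g/e.
\end{align*}
\end{thm}

\begin{proof}[Proof of Theorem \ref{gamma}]
Since $-1$ is not a power of $p$, it acts freely on the cosets of the subgroup generated by $p$ in $(\Z/N)^\times$.
So there is a CM-type $\Xi_0$ with $1\in\Xi_0=p\Xi_0$. We put
\begin{align*}
\Xi:=(\Xi_0-\{1\})\cup\{-1\},\quad\text{so that}\quad p\Xi=(\Xi_0-\{p\})\cup\{-p\}.
\end{align*}
As $p\not\equiv1$, we have $p\Xi-\Xi=\{1,-p\}$.
Let $A$ be of type $\Xi$, let $A':=A^\tau$, and let $u$ be the Frobenius isogeny.
Then $g=\varphi(N)/2$, and $e(u)=2$ by (\ref{ecm}).
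Proposition \ref{frob} and Theorem \ref{main} give $t_p(N)\geq t(u)\geq\varphi(N)/4$.
\end{proof}

The same bound holds for CM-fields which are not abelian.

\begin{crl}
Let $K$ be a CM-field of degree $2g$ with a prime $\mathfrak p\mid p$ such that $\mathfrak p\neq\bar{\mathfrak p}$ and $K_{\mathfrak p}\neq\Q_p$.
Then there are two abelian varieties of dimension $g$ with complex multiplication by $K$, and a $K$-linear isogeny $u$ of their reductions, such that $t(u)\geq g/2$.
\end{crl}

\begin{proof}
Let $\sigma\neq\sigma'$ be embeddings inducing $\mathfrak p$.
Take a CM-type $\Xi$ containing $\sigma$ and $\bar\sigma'$, and form $\Xi'$ by replacing these with $\bar\sigma$ and $\sigma'$.
For each prime above $p$, the two types contain the same number of embeddings inducing it.
By the Shimura--Taniyama formula, the Frobenius elements of the two reductions coincide in $K$ over a large finite field.
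Tate's theorem \cite{Ta} then provides a $K$-linear isogeny $u$, and $e(u)=2$ by (\ref{ecm}).
\end{proof}

\begin{rmk}
Complex multiplication is not needed.
Let $K$ be imaginary quadratic with $p$ split, and let it act with signature $(g-1,1)$ on a simple abelian variety $A$ with good reduction which is not isogenous to $A^\tau$.
Each of the two eigenspaces of $K$ contributes at most $1$ to $e(u)$.
So the Frobenius isogeny $u$ has $t(u)\geq g/2$.
\end{rmk}

The rest of the paper proves Theorem \ref{main}.
We choose a number field $k$, with place $v$ given by $k\subset\oqp$, over which $A$, $A'$ and the actions of $K$ are defined.
We may assume that $A,A'$ have good reduction over $k_v$ and that $u$ is defined over the residue field.
We put $d_v:=[k_v:\Q_p]/[k:\Q]$ and normalize $|p|=p^{-1}$.
Vectors and matrices carry the maximum norm, and $h$ is the absolute logarithmic Weil height.

Fix $k$-bases $(\partial_j)$ of $H(A)$ and $(\partial'_j)$ of $H(A')$, and let $\gamma\in\mathrm{GL}_{2g}(k_v)$ be the matrix of $u_\dR$.
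Multiplying $u$ by a power of $p$ changes neither $t(u)$ nor $e(u)$, and we do so once and for all as in Lemma \ref{lift}.
The letter $C$ denotes positive constants which depend only on the fixed data and may change from line to line.

\subsection{A matrix of full rank}

We put $B:=A\times A'$ and $G:=A^\natural\times A'^\natural=B^\natural$, with projection $\pi\colon G\to B$. Thus $\dim G=4g$.
For a square matrix $\xi$ of size $2g$, let $W_\xi\subset\Lie G$ be its graph.
It is spanned by the invariant derivations
\begin{align*}
D_{\xi,j}:=\partial_j+\sum_{s}\xi_{sj}\partial'_s\qquad(1\leq j\leq2g).
\end{align*}

\begin{lmm}\label{subgroup}
Let $\xi\in\mathrm{GL}_{2g}(\oq)$ be $K$-linear and let $G'\neq G$ be a connected algebraic subgroup.
Write $G/G'$ as an extension of an abelian variety by a vector group of dimension $b$, and put $w:=\dim W_\xi/(W_\xi\cap\Lie G')$.
Then $w\geq\max(b,1)$.
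\end{lmm}

\begin{proof}
Put $W:=W_\xi$. It is stable under $K$.
By complete reducibility for abelian varieties with $K$-action, $A$ and $A'$ have no common $K$-linear isogeny factor.
Hence every $K$-stable abelian subvariety of $B$ is a product $A_1\times A_1'$.

We first claim that every abelian subvariety $Y\subset B$ satisfies
\begin{align*}
d(Y):=\dim(W\cap H(Y))-\dim Y\leq0.
\end{align*}
We have $d(Y+Y')+d((Y\cap Y')^0)\geq d(Y)+d(Y')$.
So among the $Y$ maximizing $d$ there is a largest one.
The group $K^\times$ permutes the abelian subvarieties and preserves $d$.
Hence this largest $Y$ is $K$-stable, say $Y=A_1\times A_1'$.
As $\xi$ is invertible, $W\cap H(Y)$ injects into both $H(A_1)$ and $H(A_1')$.
Its dimension is thus at most $\dim A_1+\dim A_1'$, which proves the claim.

Now let $Y:=\pi(G')$.
The composite $Y^\natural\to G\to G/G'$ lands in a vector group, so it is zero.
This means that $H(Y)\subset\Lie G'$. By the claim,
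\begin{align*}
\dim(W\cap\Lie G')&\leq\dim(W\cap H(Y))+\dim G'-2\dim Y\\
&\leq\dim G'-\dim Y=2g-b.
\end{align*}
Hence $w\geq b$.

Suppose that $w=0$. Then $\Lie Y$ contains the image of $W$ in $\Lie B$.
The smallest abelian subvariety with this property is $K$-stable, hence a product.
It equals $B$, because $W$ maps onto $H(A)$ and onto $H(A')$.
So $Y=B$ and $\Lie G'\supset H(B)$, contradicting $G'\neq G$.
\end{proof}

We use Serre's compactification of $G$ \cite{Se}.
Let $\mathcal E$ be the vector bundle on $B$ of functions on $G$ which are affine along the fibres of $\pi$.
Then $\mathbb P(\mathcal E)$ contains $G$ as the complement of the divisor of the section $1$ of $\cO(1)$.
Choose a symmetric very ample line bundle $\cL$ on $B$ such that $\cO(1)\otimes\pi^*\cL$ is very ample.
Let $X_0,\dots,X_M$ be a $k$-basis of $H^0(B,\mathcal E\otimes\cL)$ which begins with a basis $X_0,\dots,X_m$ of $H^0(B,\cL)$.
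This embeds $G$ in $\mathbb P^M$.
A form of degree $L$ in the $X_j$ is a section of $\pi^*\cL^L$ on $G$, and is a polynomial of degree at most $L$ along the fibres of $\pi$.
For $i\leq m$, the set $X_i\neq0$ is an affine open subset of $G$ whose coordinate ring is generated by the $X_j/X_i$. These sets cover $G$.

\begin{thm}[{\cite[Th\'eor\`eme 2.1]{Ph}}]\label{zero}
There is a constant $c_1$, depending only on the embedded group $G$, with the following property.
Let $W\subset\Lie G$ be a subspace, $\Sigma\subset G$ a finite subgroup, and $L,T_0$ positive integers.
Suppose that a form of degree $L$ is not identically zero on $G$ and vanishes to order $>4gT_0$ along $W$ at each point of $\Sigma$.
Then there is a connected algebraic subgroup $G'\neq G$ such that, with $w:=\dim W/(W\cap\Lie G')$,
\begin{align*}
\binom{T_0+w}{w}\cdot\#\bigl((\Sigma+G')/G'\bigr)\cdot L^{\dim G'}\leq c_1L^{4g}.
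\end{align*}
\end{thm}

Fix an integer $c_0>c_1(2g)!$ and a prime $\ell\neq p$.
From now on $n>1$ is a power of $\ell$, and
\begin{align*}
L:=n^2,\qquad T:=4gc_0L.
\end{align*}
Choose monomials $f_1,\dots,f_\rho$ of degree $L$ whose restrictions to $G$ form a basis of the restrictions of all forms of degree $L$. Then
\begin{align*}
L^{4g}/(4g)!\leq\rho\leq(L+1)^M.
\end{align*}
For each $P\in G[n]$ choose $i=i(P)\leq m$ with $X_i(P)\neq0$. We consider the matrix
\begin{align*}
\mathcal M(\xi):=\Bigl(D_\xi^\alpha\bigl(f_j/X_{i(P)}^L\bigr)(P)\Bigr).
\end{align*}
Its columns are indexed by $j$, and its rows by the pairs $(P,\alpha)$ with $P\in G[n]$, $\alpha\in\Z_{\geq0}^{2g}$, $|\alpha|\leq T$.

\begin{prp}\label{rank}
If $\xi\in\mathrm{GL}_{2g}(\oq)$ is $K$-linear, then $\mathcal M(\xi)$ has rank $\rho$.
\end{prp}

\begin{proof}
Otherwise Theorem \ref{zero} applies with $W=W_\xi$, $\Sigma=G[n]$ and $T_0=c_0L$.
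Let $a$ and $b$ be the dimensions of the abelian part and the vector part of $G/G'$.
Since $G'$ is divisible, $G[n]$ maps onto $(G/G')[n]$, which has $n^{2a}=L^a$ elements.
We obtain $(c_0L)^w/w!\leq c_1L^b$.
As $\max(b,1)\leq w\leq2g$ by Lemma \ref{subgroup}, this contradicts the choice of $c_0$.
\end{proof}

\subsection{A measure of approximation}

Let $k_1\supset k$ be a number field over which $\xi$ and the points of $G[n]$ are defined. For a place $\nu$ of $k_1$ we put
\begin{align*}
\|P\|_\nu:=\max_{0\leq j\leq M}|(X_j/X_{i(P)})(P)|_\nu,\qquad\|\xi\|_\nu:=\max(1,|\xi|_\nu).
\end{align*}

\begin{lmm}\label{arith}
\begin{enumerate}
\item Each entry in the row $(P,\alpha)$ is a polynomial over $k$, of degree at most $CL$, in the entries of $\xi$ and the $(X_j/X_{i(P)})(P)$.
The sum of the absolute values of its coefficients (their maximum if $\nu$ is finite) is at most $\exp(c_\nu L\log L)$.
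Here $c_\nu\leq C$, and $c_\nu=0$ unless $\nu$ lies above a fixed finite set of places of $\Q$.
\item We have $h(P)\leq C\log L$ for $P\in G[n]$.
\end{enumerate}
\end{lmm}

\begin{proof}
Each $\partial_s$ or $\partial'_s$ sends each $X_j/X_i$ to a fixed polynomial over $k$ in the $X_{j'}/X_i$.
So one derivation raises the degree by at most $C$.
It multiplies the size of the coefficients by at most $CL$, and by at most $1$ outside a fixed finite set of places.
At most $T\leq CL$ derivations occur, whence the first assertion.

Multiplication by $\ell$ on $G$ is an affine isomorphism on the fibres of $\pi$.
It therefore extends to an endomorphism of $\mathbb P(\mathcal E)$ with $[\ell]^*\cO(1)\cong\cO(1)$.
Thus $h_{\cO(1)}(\ell P)=h_{\cO(1)}(P)+O(1)$, and $nP=0$ gives $h_{\cO(1)}(P)=O(\log n)$.
Finally $h_\cL$ is bounded on the torsion points of $B$.
\end{proof}

The following estimate is the only place where the isogeny $u$ and the number $e$ enter. It is proved in \S\ref{secsmall}.

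\begin{prp}\label{small}
Let $U$ be a positive integral multiple of $\log p$, and put $k':=k_v(G[n])$.
There is a subspace $\mathcal S\subset k'^{\rho}$ of codimension at most $CL^{3g-e}U^e$ with the following property.
If $(x_j)\in\mathcal S$, $\max|x_j|\leq1$ and $f=\sum x_jf_j$, then
\begin{align*}
\bigl|D_\gamma^\alpha(f/X_i^L)(P)\bigr|\leq\exp(-U)\Bigl(C\max_j|(X_j/X_i)(P)|\Bigr)^{L+|\alpha|}
\end{align*}
for all $P\in G[n]$, all $i\leq m$ with $X_i(P)\neq0$, and all $\alpha$.
\end{prp}

We now let $U$ be the largest integral multiple of $\log p$ such that
\begin{align}\label{U}
U\leq c_2L^{1+g/e}.
\end{align}
Here $c_2>0$ is a constant so small that $\mathcal S$ has codimension at most $\rho/2$.
We take $L$ large, so that $U>0$.

\begin{dfn}
For $x\in k_1^s$ and $\theta\in k_v^s$ we put
\begin{align*}
m_U(x,\theta):=\frac1{[k_1:k]}\sum_{\sigma}\min\Bigl(U,\log^+\frac1{|\sigma x-\theta|}\Bigr),
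\end{align*}
where $\sigma$ runs over the embeddings $k_1\to\Cp$ extending that of $k$. This does not depend on $k_1$.
\end{dfn}

\begin{prp}\label{measure}
Every $K$-linear $\xi\in\mathrm{GL}_{2g}(\oq)$ satisfies
\begin{align*}
m_U(\xi,\gamma)\leq CL\,(h(\xi)+\log L).
\end{align*}
\end{prp}

\begin{proof}
By Proposition \ref{rank}, $\mathcal M(\xi)$ has a non-zero minor $\Delta\in k_1$ of size $\rho$.
By Lemma \ref{arith}, at every place $\nu$ we have
\begin{align}\label{trivial}
\log|\Delta|_\nu\leq\sum_{(P,\alpha)}\bigl(c_\nu L\log L+CL\log\|P\|_\nu+CL\log\|\xi\|_\nu\bigr).
\end{align}
The sum is over the $\rho$ rows of $\Delta$, and we have enlarged $c_\nu$ at the infinite places to absorb $\log\rho!$.

Let $\nu\mid v$ be given by $\sigma\colon k_1\to\Cp$, and put $\mu_\sigma:=\min(U,\log^+|\sigma\xi-\gamma|^{-1})$.
We claim that $\rho\mu_\sigma/2$ can be subtracted from the right-hand side of (\ref{trivial}), after enlarging the constants.
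We may assume that $\mu_\sigma>0$.

The number $\sigma\Delta$ is a determinant of the same shape, formed with $\sigma\xi$ and the points $\sigma P$, which again lie in $G[n]$.
Choose a basis of the unit ball of $k'^\rho$, as a module over the integers of $k'$, with at least $\rho/2$ members in $\mathcal S$.
Changing the columns to this basis does not change $|\sigma\Delta|$, and all entries keep their previous bounds.
Consider an entry in a column belonging to $\mathcal S$.
If we replace $\sigma\xi$ with $\gamma$, then by Lemma \ref{arith} it changes by at most
\begin{align*}
\exp(-\mu_\sigma+CL\log L)\,\|P\|_\nu^{CL}.
\end{align*}
By Proposition \ref{small} the new entry satisfies the same bound, since $\mu_\sigma\leq U$.
So each such column contributes a factor $\exp(-\mu_\sigma)$, and the claim follows.

The product formula for $\Delta$ now gives
\begin{align*}
0\leq-\frac\rho2\,d_v\,m_U(\xi,\gamma)+C\rho L\Bigl(\log L+h(\xi)+\max_{P\in G[n]}h(P)\Bigr).
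\end{align*}
We conclude by the second part of Lemma \ref{arith}.
\end{proof}

\subsection{Algebraic approximations}

It remains to produce algebraic points which are close to $\gamma$ on average.
We use the following consequence of Zhang's inequality, in which heights and intersection numbers are normalized by the degree of the base field.

\begin{thm}[{\cite[Theorem 1.10]{Zh}}]\label{zhang}
Let $\overline{\mathcal N}$ be an ample line bundle with a semipositive adelic metric on a projective variety $Y$ of dimension $t$ over a number field. Then
\begin{align*}
\inf_{y\in Y(\oq)}h_{\overline{\mathcal N}}(y)\leq\frac{\overline{\mathcal N}^{\,t+1}}{(t+1)\deg_{\mathcal N}Y}.
\end{align*}
\end{thm}

\begin{lmm}\label{approx}
Let $t,D\geq1$ be integers and let $\theta\in k_v^t$ satisfy $|\theta|\leq1$. There is $x\in\oq^t$ with
\begin{align*}
d_v\,m_U(x,\theta)\geq D\,h(x)+\frac{d_vU}{(t+2)D^t}.
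\end{align*}
\end{lmm}

\begin{proof}
Moving $\theta$ by at most $\exp(-U)$ does not change $m_U$, so we may assume that $\theta\in k^t$.
On $\mathbb P^t_k$ let $\overline\cO$ be $\cO(1)$ with the metrics given by $\max_j|x_j|$ at all places.
Let $\overline\cO'$ be the same, except that at $v$ we use
\begin{align*}
\max\bigl(\exp(-U)|x_0|,\ |x_1-\theta_1x_0|,\ \dots,\ |x_t-\theta_tx_0|\bigr).
\end{align*}
This is the standard metric in other linear coordinates, so it is semipositive.
The height for $\overline\cO'$ equals $h(x)-d_vm_U(x,\theta)$ on the affine part $x_0=1$, and equals $h$ on the hyperplane $x_0=0$.

We have $\overline\cO^{\,t+1}=0$.
The new norm on vectors is at most the old one, and intersection numbers of semipositive bundles are monotone in the metrics.
Hence $\overline\cO^{\,j}\cdot\overline\cO'^{\,t+1-j}\leq0$ for all $j$.

We compute $\overline\cO'^{\,t+1}$ with the section $x_0$.
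The hyperplane $x_0=0$ contributes $0$, and so does every place other than $v$.
At $v$ the curvature measure is the unit mass at the Gauss point of the polydisc $|x-\theta|\leq\exp(-U)$, where the section $x_0$ has norm $\exp(U)$.
Thus $\overline\cO'^{\,t+1}=-d_vU$.

It follows that $\overline{\mathcal N}:=(D-1)\overline\cO+\overline\cO'$ has degree $D^t$ and satisfies $\overline{\mathcal N}^{\,t+1}\leq-d_vU$.
By Theorem \ref{zhang} there is a point of height at most $-d_vU/((t+2)D^t)$.
This height is negative, so the point lies in the affine part. It satisfies the stated inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $t:=t(u)<g/e$.
If $t=0$, we may assume from the start that $\gamma$ has entries in $k$.
Then Proposition \ref{measure} with $\xi=\gamma$ gives $U\leq CL\log L$, which contradicts the choice (\ref{U}) for large $L$.

Let $t\geq1$, and let $V$ be the Zariski closure of $\gamma$ over $k$ in the affine space of matrices.
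It has dimension $t$, and all its points are $K$-linear.
Choose a finite surjective $k$-morphism $q\colon V\to\mathbb A^t$, scaled so that $\theta:=q(\gamma)$ satisfies $|\theta|\leq1$.
Since $\gamma$ is a generic point of $V$, the map $q$ is \'etale at $\gamma$.
By the inverse function theorem, every $y\in\Cp^t$ close enough to $\theta$ has a preimage $\eta\in V(\Cp)$ with $\det\eta\neq0$ and $|\eta-\gamma|\leq C|y-\theta|$.

For $x\in\oq^t$, let $Z$ be the set of invertible $\xi\in V(\oq)$ with $q(\xi)=x$.
As $q$ is finite, we have $\#Z\leq C$ and $h(\xi)\leq C(h(x)+1)$ for $\xi\in Z$.
An embedding $\sigma$ over $k$ maps $Z$ onto the set of invertible points of $V(\Cp)$ above $\sigma x$.
Hence, by Proposition \ref{measure},
\begin{align}\label{down}
m_U(x,\theta)\leq C+\sum_{\xi\in Z}m_U(\xi,\gamma)\leq C_1L\,(h(x)+\log L).
\end{align}
Here $C_1$ is an integer independent of $x$ and $L$.

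Take $x$ as in Lemma \ref{approx} with $D:=C_1L$.
Since $d_v\leq1$, the terms in $h(x)$ cancel against those of (\ref{down}), and we obtain
\begin{align*}
U\leq CL^{t+1}\log L.
\end{align*}
But $U\geq\frac12c_2L^{1+g/e}$ for large $L$, and $g/e>t$. This is a contradiction.
\end{proof}

\section{On the $p$-adic estimate}\label{secsmall}

We now prove Proposition \ref{small}.
Let $O$ be the ring of integers of $k_v$.
Let $\mathcal A,\mathcal A'$ be the abelian schemes over $O$ extending $A,A'$, and let $\cG,\cG'$ be their universal vector extensions.
A hat denotes $p$-adic completion.
The bundle $\cL$ extends to an ample line bundle on $\mathcal B:=\mathcal A\times\mathcal A'$, which we again call $\cL$.

Let $\cG_1$ be the push-out of $\cG$ along multiplication by $p$ on its vector part.
The natural map $\iota\colon\cG\to\cG_1$ identifies the algebraic generic fibres.
Over an affine open subset $\operatorname{Spf}R$ of $\wh{\mathcal A}$ on which $\cG$ has a section, we have
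\begin{align}\label{chart}
\wh\cG=\operatorname{Spf}R\langle y_1,\dots,y_g\rangle,\qquad
\wh\cG_1=\operatorname{Spf}R\langle py_1,\dots,py_g\rangle,
\end{align}
where the $y_j$ are linear coordinates on the vector part.
So the rigid generic fibres of $\wh\cG$ and $\wh\cG_1$ are tubes of radius $1$ and $p$ in $A^\natural$.

\begin{lmm}\label{lift}
After multiplying $u$ by a power of $p$, there is a homomorphism $\psi\colon\wh\cG_1\to\wh\cG'$ whose differential on the generic fibre is $\gamma$ and whose reduction lies over $u$.
\end{lmm}

\begin{proof}
By Drinfeld's lemma \cite[Lemma 1.1.3]{Kz}, the product of $u$ with a suitable power of $p$ lifts to a homomorphism of abelian schemes over $O/p^2$.
The ideal $(p^2)$ has topologically nilpotent divided powers.
The universal vector extension is a crystal for such thickenings, and its Lie algebra is the dual of the first crystalline cohomology \cite[Chap.~II]{MM}.
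We thus obtain a homomorphism $\psi_0\colon\wh\cG\to\wh\cG'$ whose reduction lies over this multiple of $u$.
By the functoriality of the Berthelot--Ogus isomorphism, its differential is the corresponding multiple of $\gamma$.

By the definition of the push-out, multiplication by $p$ on $\cG$ factors as $\iota'\circ\iota$ with $\iota'\colon\cG_1\to\cG$.
We put $\psi:=\psi_0\circ\iota'$ and multiply $u$ by $p$ once more.
\end{proof}

Since $e(u)\leq e\leq g$, there is a subspace $F_0\subset F(A)\otimes k_v$ of dimension $g-e$ with $\gamma F_0\subset F(A')\otimes k_v$.
We choose the coordinates in (\ref{chart}) so that $F_0$ is given by $y_1=\dots=y_e=0$.

As $p\nmid n$, the group schemes $\cG[n]$ and $\cG'[n]$ are finite \'etale.
So $k'$ is unramified over $k_v$, and all $n$-torsion points are integral.
We extend scalars to $k'$ and identify $k'^\rho$ with the span of the $f_j$.

\begin{proof}[Proof of Proposition \ref{small}]
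For $Q\in A'^\natural[n]$ we consider the translated graph
\begin{align*}
\psi_Q\colon\wh\cG_1\to\wh\cG_1\times\wh\cG',\qquad x\mapsto(x,\psi(x)+Q).
\end{align*}
On the special fibre, its composite with the projection to $\mathcal B$ factors through
\begin{align*}
j_Q\colon\bar A\to\bar A\times\bar A',\qquad a\mapsto(a,u(a)+\bar Q).
\end{align*}
The line bundle $\cL_Q:=j_Q^*\cL$ on $\bar A$ is ample, and its numerical class does not depend on $Q$.
Hence $h^0(\bar A,\cL_Q^L)\leq CL^g$.

\smallskip
\emph{Step 1. Two norms.}
Fix $Q$. Cover $\wh{\mathcal A}$ by finitely many charts as in (\ref{chart}), each of which is mapped by $j_Q$ into an open set where $\cL$ has a generator $s$.
For $f\in k'^\rho$ we expand on each chart
\begin{align*}
\psi_Q^*(f/s^L)=\sum_{\mu\in\Z_{\geq0}^g}b_\mu y^\mu\qquad(b_\mu\in R[\tfrac1p]).
\end{align*}
We give $R[\frac1p]$ the norm with unit ball $R$, and put
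\begin{align*}
|f|_0:=\max|b_\mu|,\qquad|f|_1:=\max|b_\mu|\,p^{|\mu|},
\end{align*}
where the maxima run over all charts and all $\mu$.
These are the supremum norms of $\psi_Q^*f$ on the tubes of radius $1$ and $p$.
They are seminorms on $k'^\rho$ with the same kernel, and they take values in $|k'|$.
The sections $X_j$ are bounded on the quasi-compact generic fibre of $\wh\cG_1\times\wh\cG'$. Hence
\begin{align}\label{outer}
|f|_1\leq C^L\quad\text{if $f=\sum x_jf_j$ with $\max|x_j|\leq1$},
\end{align}
with $C$ independent of $n$ and $Q$.

The map $\psi_Q$ carries the invariant vector field $\nu\in F_0$ to $(\nu,\gamma\nu)$, which is tangent to the fibres of $\pi$.
Along these fibres $f/s^L$ is a polynomial of degree at most $L$. Therefore
\begin{align}\label{poly}
b_\mu=0\quad\text{if}\quad\mu_{e+1}+\dots+\mu_g>L.
\end{align}

\smallskip
\emph{Step 2. Counting the functions which are not small.}
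By the theorem of elementary divisors, the quotient of $k'^\rho$ by the common kernel has a basis which is orthonormal for $|\cdot|_0$ and orthogonal for $|\cdot|_1$.
Call a member $f$ of this basis \emph{exceptional} if $|f|_1<\exp(U)$.
Put $\lambda:=U/\log p$.

For an exceptional $f$ we have $|b_\mu|<1$ whenever $|\mu|\geq\lambda$.
By this and (\ref{poly}), the reduction of $\psi_Q^*f$ on the special fibre of $\cG$ is a global section of $\cL_Q^L\otimes\mathcal P$ on $\bar A$.
Here $\mathcal P$ is the sheaf spanned locally by the monomials $y^\mu$ with
\begin{align*}
\mu_1+\dots+\mu_e<\lambda,\qquad\mu_{e+1}+\dots+\mu_g\leq L.
\end{align*}
This sheaf is well defined, because a change of chart translates the $y_j$ by functions on the base.
For the same reason, its filtration by total degree has graded pieces which are direct sums of copies of $\cO_{\bar A}$.
Its rank is at most $\lambda^e(L+1)^{g-e}$.

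The reductions of an orthonormal family are linearly independent.
So the number of exceptional members is at most
\begin{align*}
h^0(\bar A,\cL_Q^L\otimes\mathcal P)\leq CL^{g}\,U^eL^{g-e}.
\end{align*}
Let $\mathcal S_Q\subset k'^\rho$ be the inverse image of the span of the other members.
On it we have $|f|_0\leq\exp(-U)|f|_1$.
There are $n^{2g}=L^g$ points $Q$. Hence
\begin{align*}
\mathcal S:=\bigcap_Q\mathcal S_Q
\end{align*}
has codimension at most $CL^{3g-e}U^e$.

\smallskip
\emph{Step 3. Derivatives at torsion points.}
Let $f\in\mathcal S$ have coefficients of absolute value at most $1$, and let $P=(P_1,P_2)\in G[n]$.
Then $Q:=P_2-\psi(P_1)$ is an $n$-torsion point.
There is a radius $r_0>0$, independent of $n$ and $P$, such that for $|z|\leq r_0$ the point $\exp z$ lies in the kernel of reduction of $\cG$ and
\begin{align*}
P(z):=P+\exp(z,\gamma z)=\psi_Q(P_1+\exp z).
\end{align*}
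Let $s$ be the generator of $\cL$ attached to a chart containing the image of $P_1$.
By Step 2 and (\ref{outer}),
\begin{align*}
|(f/s^L)(P(z))|\leq\exp(-U)\,C^L\qquad(|z|\leq r_0).
\end{align*}

Put $\Lambda:=\max_j|(X_j/X_i)(P)|\geq1$.
The sections $X_0,\dots,X_m$ have no common zero on $B$, so $\max_{j\leq m}|X_j/s|\geq1/C$ at every point.
In particular $|(X_i/s)(P)|\geq1/(C\Lambda)$.
The analytic function $(X_i/s)(P(z))$ is bounded by $C$ on $|z|\leq r_0$.
Its absolute value is therefore constant on a polydisc of radius $1/(C'\Lambda)$, for a suitable constant $C'$.
On this polydisc we have
\begin{align*}
|(f/X_i^L)(P(z))|\leq\exp(-U)\,(C\Lambda)^L.
\end{align*}
The number $D_\gamma^\alpha(f/X_i^L)(P)$ is $\alpha!$ times the coefficient of $z^\alpha$ in this function, and $|\alpha!|\leq1$.
Cauchy's inequality gives the required bound.
\end{proof}

\end{document}
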